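\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{assertion}{Assertion}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\newcommand{\st}{\mathsf t}

\title{Growth Functions of Groups\\ and Cancellative Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\footnotesize {\bf Abstract.} Let $f(n)$ be the logarithm of the number of elements in the ball of radius $n$ of a finitely generated group or cancellative monoid. We show that $f$ is equivalent to a concave function. Conversely, for every non-decreasing concave function $g$, we construct a Cayley graph of a group with $f(n)=g(n)+O(n^{0.87})$. Among the functions whose increments over a bounded range of scales are at least $n^{\alpha_0}$, where $\alpha_0=0.7674\ldots$ is the growth exponent of the Grigorchuk group, concavity is necessary and sufficient for being realized by a group up to equivalence.}

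\tableofcontents

\section{Introduction}

Counting the balls $\Gamma_n$ in the Cayley graph of a cancellative monoid $\Gamma$ with a finite generating system $G$, we obtain the function
\[
f_{\Gamma,G}(n):=\log\#\Gamma_n ,
\]
which we call the {\it log-volume}. We ask which functions arise in this way. For groups, and up to a linear rescaling of $n$, the question goes back to Milnor \cite{M} and Grigorchuk \cite{G1}. Saito's theory of limit elements \cite{Sa} depends on the numbers $\#\Gamma_n$ themselves, through the singularities of the series $\sum\#\Gamma_nt^n$, and so raises the question without any rescaling.

Our answer is that, above a certain threshold, the log-volumes are described by the concave functions. Let $\eta=2.4675\ldots$ be the real root of $X^3=X^2+2X+4$, and put
\[
\alpha_0:=\frac{\log2}{\log\eta}=0.7674\ldots,\qquad
\alpha_1:=\frac{\log15}{\log(45/2)}=0.8697\ldots.
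\]
We prove the following three statements.

\smallskip
i) {\it The log-volume of any finitely generated cancellative monoid is equivalent to a concave function} (2.2 {\bf Theorem 1}).

ii) {\it For any non-decreasing concave $g$, there is a Cayley graph of a group with}
\[
\log\#\Gamma_n=g(n)+O(n^{\alpha_1}).
\]
{\it If $g(n)\ge n^\beta$ for some $\beta>\alpha_0$, there is one with $\log\#\Gamma_n/g(n)\to1$} (6.3 {\bf Theorem 2}).

iii) {\it A non-decreasing function $u$ with $u(Cx)\ge u(x)+x^{\alpha_0}$ for some $C$ is equivalent to the log-volume of a group if and only if it is equivalent to a concave function} (7.2 {\bf Theorem 3}).

\smallskip
In particular, the growth types of finitely generated groups are completely determined after multiplication by the single function $\exp(n^{\alpha_0})$ (7.2 Corollary). We obtain no realization below this threshold.

The closest earlier result is due to Bartholdi and Erschler \cite{BE2}. They realize, up to equivalence, the functions with $u(2x)\le2u(x)\le u(\eta x)$. This condition asks for a definite relative increase at every scale, and it is not necessary. Groups of oscillating growth were constructed by Grigorchuk \cite{G1}, Brieussel \cite{Br} and Kassabov and Pak \cite{KP}. Statement iii) gives a necessary and sufficient condition which allows such oscillations. As far as we know, the published results on groups of intermediate growth determine $\log\#\Gamma_n$ at best up to a bounded factor, so that ii) is new already for $g(n)=n^\beta$ or $n/\log n$. The number $\alpha_0$ is the growth exponent of the first Grigorchuk group (\cite{Ba}, \cite{EZ}). For semigroups without the cancellation condition, the growth types were characterized by Bell and Zelmanov \cite{BZ}.

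The argument falls into two parts of unequal length. The necessity of concavity occupies \S2. It comes from the standard passage from small tripling to higher powers of a set (see \cite{T}), although we have not seen this consequence recorded. The constructions occupy \S3--7, and we now describe them.

In \S3 we fix notation, and observe that a lamplighter group realizes a concave function with integer slopes. In \S4 we recall two tools for the Grigorchuk recursion, namely the norm of Bartholdi \cite{Ba} and a substitution of Bartholdi and Erschler \cite{BE1}.

In \S5 we introduce a {\it relay}. It transforms a marked group with log-volume $f(x)$ into one with log-volume about $Df(\theta x/D)$, where $\theta<1$. The upper estimate counts crossings of a line on which every generator closes one of three gates. This mechanism is Grigorchuk's, in the form given to it in \cite{N} and \cite{BNZ}. The new point is that our relay is exact in two respects. The rate $\theta=2/3$ is attained for arbitrary words, up to a bounded error. Moreover, a linear code placed at three gates enlarges the dimension of the alphabet by the factor $1/\theta$. Thus the relay refines the available slopes by the factor $2/3$, and loses only a bounded number of bits in each letter.

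In \S6 we stack infinitely many relays, with a lamplighter group on each floor, and prove ii). In \S7 we prove iii) by means of a diagonal product of finite groups. The use of diagonal products to prescribe an asymptotic invariant follows \cite{KP} and \cite{BrZ}. Some open problems are collected in \S8.

\section{Concavity of the log-volume}

We show that the increment of a log-volume between $n$ and $3n$ bounds all of its later slopes, and we deduce concavity up to equivalence.

\subsection{Log-volume and equivalence.}

All logarithms are to the base $2$. For a monoid $\Gamma$ with a finite generating system $G$, put $\Gamma_n:=(G\cup\{e\})^n$ and $f_{\Gamma,G}(x):=\log\#\Gamma_{\lfloor x\rfloor}$ for real $x\ge0$. By a {\it concave function} we always mean a non-decreasing concave function from $[0,\infty)$ to $[0,\infty)$.

\begin{definition}
Two non-decreasing functions $u,v$ are {\it equivalent}, written $u\simeq v$, if there is $C$ such that $u(x)\le v(Cx)$ and $v(x)\le u(Cx)$ for all large $x$.
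\end{definition}

This is the usual equivalence of the growth functions $2^u$ and $2^v$. The class of $f_{\Gamma,G}$ does not depend on $G$. Note that $u$ and $2u$ need not be equivalent if $u$ is nearly constant over long ranges of scales.

\subsection{The concave majorant.}

\begin{thm}
The log-volume $f$ of a finitely generated cancellative monoid $\Gamma$ is equivalent to a concave function $g$. If $\Gamma$ embeds in a group, one can arrange that $f(n)\le g(n)\le f(6n)$ for all integers $n\ge1$.
\end{thm}

\begin{proof}
We begin with a well-known dichotomy (cf.\ \cite{G2}). If $a\Gamma\cap b\Gamma=\emptyset$ for some $a,b\in\Gamma$, then the $2^n$ words of length $n$ in $a,b$ are distinct, and $f(x)\simeq x$. Otherwise $\Gamma$ embeds in a group, by Ore's theorem. So we assume that it does.

For finite non-empty subsets $U,V,W$ of a group, one has Ruzsa's inequality
\[
\#U\cdot\#(VW)\le\#(VU)\cdot\#(U^{-1}W).
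\]
Indeed, after fixing one factorization of each element of $VW$, the map $(u,vw)\mapsto(vu,u^{-1}w)$ is injective. For $m\ge n$, we apply it to $(U,V,W)=(\Gamma_n^{-1},\Gamma_n^{-1},\Gamma_{2n})$ and to $(\Gamma_n,\Gamma_{m-n},\Gamma_{2n})$:
\begin{align*}
\#\Gamma_n\cdot\#(\Gamma_n^{-1}\Gamma_{2n})&\le\#\Gamma_{2n}\cdot\#\Gamma_{3n},\\
\#\Gamma_n\cdot\#\Gamma_{m+n}&\le\#\Gamma_m\cdot\#(\Gamma_n^{-1}\Gamma_{2n}).
\end{align*}
With $\Delta_n:=f(3n)-f(n)$, these give
\begin{equation}
f(m+n)-f(m)\le2\Delta_n\qquad(m\ge n).
\end{equation}
Hence the affine function $L_n(x):=f(n)+2\Delta_nx/n$ majorizes $f$ on $[0,\infty)$. The function $g:=\inf_{n\ge1}L_n$ is concave, $f\le g$, and $g(n)\le L_{2n}(n)=f(6n)$.
\end{proof}

\begin{example}
Put $x_i:=2^{2^i}$ and $u(x):=x^{\alpha_0}+\sup_i\min(x,x_i)/i!$. Then $u$ is increasing and subadditive, and $u(3x)\ge u(x)+x^{\alpha_0}$. However, $u$ is not equivalent to any log-volume. For large $i$, the supremum equals $M_i:=x_i/i!$ on $[x_i,(i+1)x_i]$, and is at least $3M_i$ at $3(i+1)x_i$. Suppose that $u\simeq g$, with $g$ concave and with constant $C$. Then
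\[
M_i\le g(Cx_i)\le g(2Cx_i)\le M_i+O(x_i^{\alpha_0}).
\]
By concavity, $3M_i\le g(3C(i+1)x_i)\le M_i+O(ix_i^{\alpha_0})$, which is false for large $i$.
\end{example}

\section{Marked groups}

We work with groups generated by two finite vector spaces over $\F$. For such groups, a ball in a direct product is exactly the product of the balls.

\subsection{Words and products.}

Let $P,Q$ be finite $\F$-vector spaces. A {\it $(P,Q)$-group} $\Gamma$ is a quotient of the free product $P*Q$. A {\it word of length} $n$ is an expression
\[
a_0b_1a_1\cdots b_na_n\qquad(a_t\in P,\ b_t\in Q),
\]
in which zero letters are allowed. We denote by $\Gamma_n$ the set of values of these words, and put $f_\Gamma(x):=\log\#\Gamma_{\lfloor x\rfloor}$. For $n\ge1$, the set $\Gamma_n$ is the ball of radius $n$ for the symmetric generating system $G:=\Gamma_1\setminus\{e\}$. One has
\begin{equation}\label{lip}
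f_\Gamma(0)\le\dim P,\qquad f_\Gamma(x+1)\le f_\Gamma(x)+\dim P+\dim Q .
\end{equation}
If $\Gamma'$ is a $(P',Q')$-group, then $\Gamma\times\Gamma'$ is a $(P\oplus P',Q\oplus Q')$-group, and
\begin{equation}\label{prod}
f_{\Gamma\times\Gamma'}=f_\Gamma+f_{\Gamma'} .
\end{equation}

\subsection{Wreath products.}

Let $Y$ be a finite set. We compute in $\Gamma\wr\mathfrak S_Y$ as follows. On each point of $Y$ stands a {\it particle}, named after its initial position. It carries an element of $\Gamma$, initially $e$. An element $(g_y)_{y\in Y}\,\pi$ first {\it writes} $g_y$ at $y$, that is, multiplies the load of the particle now at $y$ by $g_y$ on the right. It then moves the particles by $\pi$. The load of the particle $y$ after a product $w$ of such elements is the {\it section} $w_y$. The element $w$ is determined by its permutation and its sections.

\subsection{Lamplighter groups.}

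Let the infinite dihedral group $D_\infty$ act on $\Z$ and on $\Z/m$ through the reflections $\rho_0(u):=-u$ and $\rho_1(u):=1-u$. We put $\Z/\infty:=\Z$. For a list $\mathbf m=(m_1,\dots,m_r)$ with $r\ge0$ and $1\le m_l\le\infty$, define
\[
L(\mathbf m):=\Bigl(\bigoplus_{l=1}^r\F[\Z/m_l]\Bigr)\rtimes D_\infty .
\]
We call the basis vectors {\it lamps}. This is a $(\langle\rho_1\rangle,\langle\rho_0\rangle\oplus\F^r)$-group, where $\F^r$ is spanned by the $r$ lamps at $0$.

\begin{assertion}
Put $h(x):=\sum_l\min(x,m_l)$. For integers $n\ge0$, one has
\begin{equation}\label{lamp}
h(n)\le f_{L(\mathbf m)}(n)\le h(n)+2\log(n+1)+3 .
\end{equation}
If $m_l\ge2n+1$ for all $l$, then the projection $L(\infty,\dots,\infty)\to L(\mathbf m)$ is injective on the values of the words of length $n$.
\end{assertion}

\begin{proof}
The letter $b_t$ changes the lamps at $p_t(0)$, where $p_t\in D_\infty$ is the image of the preceding prefix. We have $p_1(0)\in\{0,1\}$ and $|p_{t+1}(0)-p_t(0)|\le1$. So these positions fill an interval of at most $n$ integers in $[-n,n]$. The image of the whole word in $D_\infty$ takes at most $4n+4$ values. This gives the upper bound and the last statement. For the lower bound, take $a_t=\rho_1$ and $b_t\in\rho_0+\F^r$, so that $n$ consecutive positions are visited.
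\end{proof}

\section{The Grigorchuk recursion}

We recall the two estimates which produce the exponent $\alpha_0$. They are due to \cite{Ba} and \cite{BE1}. We include the proofs because we use them in a free product.

\subsection{Contraction.}

Let $V=\{e,\sfb,\sfc,\sd\}$ be the Klein group. Put $\Phi:=\langle\sa\rangle*(V\times\langle\st\rangle)$, where $\sa$ has order $2$ and $\st$ has infinite order. Define a homomorphism $\Phi\to\Phi\wr\mathfrak S_{\{0,1\}}$ by sending $\sa$ to the transposition and
\[
\sfb\mapsto(\sa,\sfc),\quad\sfc\mapsto(\sa,\sd),\quad\sd\mapsto(e,\sfb),\quad\st\mapsto(e,\st).
\]
By iteration, an element $w\in\Phi$ acts on $X_j:=\{0,1\}^j$ as an automorphism of the binary tree, and has sections $w_v\in\Phi$ for $v\in X_j$.

Put $\kappa:=2/\eta=\eta^{\alpha_0-1}$, so that $\kappa^3+\kappa^2+\kappa=2$. Give $\sa,\sfb,\sfc,\sd$ the weights $1-\kappa^3$, $\kappa^3$, $1-\kappa^2$, $1-\kappa$, and give $x\st^q$ the weight of $x\in V$. Let $\|w\|$ be the total weight of the reduced word of $w$. This is subadditive, since $\|\sfb\|=\|\sfc\|+\|\sd\|$.

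\begin{assertion}
For $w\in\Phi$ and $j\ge0$, one has
\begin{equation}\label{contr}
\sum_{v\in X_j}\|w_v\|\le\kappa^j\|w\|+2^j .
\end{equation}
\end{assertion}

\begin{proof}
We have $\|\sa\sfb\|=1$, $\|\sa\sfc\|=\kappa$ and $\|\sa\sd\|=\kappa^2$. So the two sections of any $x\in V\times\langle\st\rangle$ have total weight at most $\kappa(\|\sa\|+\|x\|)$. Hence $\|w_0\|+\|w_1\|\le\kappa\|w\|+1$, and we iterate.
\end{proof}

\subsection{A substitution.}

On words in the three {\it blocks} $\sa\sfb,\sa\sfc,\sa\sd$, define
\[
\zeta:\quad\sa\sfb\mapsto\sa\sfb\,\sa\sd\,\sa\sfc,\qquad\sa\sfc\mapsto\sa\sfb\,\sa\sfb,\qquad\sa\sd\mapsto\sa\sfc\,\sa\sfc .
\]
Put $u_j:=\zeta^j((\sa\sfb)^{16})$.

\begin{assertion}
{\rm i)} The word $u_j$ has $O(\eta^j)$ letters.

{\rm ii)} It fixes $X_j$, and each of its sections there is $(\sa\sfb)^{\pm16}$. It fixes $X_{j+3}$, and its sections there are trivial.

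{\rm iii)} Every $v\in X_j$ is moved to $1^j$ by a non-empty prefix $p(v)$ of $u_j$ consisting of whole blocks.
\end{assertion}

\begin{proof}
i) One checks on the three blocks that $\|\zeta(w)\|=\eta\|w\|$.

For ii) and iii), we follow the two particles on $X_1$. Each block exchanges them. The blocks $\sa\sfb,\sa\sfc,\sa\sd$ write $\sfc,\sd,\sfb$ on the particle arriving at $1$, and $\sa,\sa,e$ on the particle arriving at $0$. Induction on the number of blocks of a word $p$ now gives the following. After $\zeta(p)$, the particle $1$ carries $p$ if it stands at $1$, and $p\sa$ if it stands at $0$. The same holds for the particle $0$, with $\sa p$ in place of $p$. Moreover, during the image of the last block of $p$, each particle stands at $1$ with the load $p$ (resp.\ $\sa p$) at the end of some block.

The last sentence gives iii) by induction on $j$: for $v=1v'$ use the prefix $p(v')$ of $u_{j-1}$, and for $v=0v'$ use $p(v'\sa)$. Since $u_j$ has an even number of blocks, it fixes $X_1$, with sections $\sa u_{j-1}\sa$ and $u_{j-1}$. This gives the first half of ii). The second half follows from $(\sa\sfb)^2\mapsto(\sfc\sa,\sa\sfc)$, $(\sa\sfc)^2\mapsto(\sd\sa,\sa\sd)$ and $(\sa\sd)^2\mapsto(\sfb,\sfb)$.
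\end{proof}

\section{Relays}

A relay distributes one word among finitely many particles. We construct relays for which the total length of the sections is known up to a bounded error, and for which the new alphabet has about $3/2$ times the dimension of the old one.

\subsection{Relay systems.}

\begin{definition}
A {\it relay} $\RR$ from $(P,Q)$ to $(P',Q')$ consists of

i) a finite set $Y$ with an action of $P$ and an action of $Q$,

ii) two disjoint $Q$-invariant subsets $Y'$ and $Y''$ of $Y$,

iii) linear maps $\phi_y:Q\to P'$ for $y\in Y'$ and $\phi_y:Q\to Q'$ for $y\in Y''$, which depend only on the $Q$-orbit of $y$.
\end{definition}

Let $\Gamma$ be a $(P',Q')$-group. A letter $a\in P$ only moves the particles. A letter $b\in Q$ writes $\phi_y(b)$ at each $y\in Y'\cup Y''$, and then moves the particles. By iii), this defines homomorphisms from $P$ and $Q$ to $\Gamma\wr\mathfrak S_Y$. Their images generate a $(P,Q)$-group $\RR\Gamma$.

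Fix a word of length $n$. A {\it run} of a particle is a maximal sequence of writings on it in $Y''$ which is not interrupted by a writing on it in $Y'$. Here writings of zero letters count. If the particle $y$ has $n_y$ runs, then its section is a word of length $n_y$ over $(P',Q')$. Clearly $n_y\le n$.

From now on, we put
\[
K:=\{(k_j)_{j\in\Z/3}\in\F^3\mid k_0+k_1+k_2=0\},\qquad A:=K\oplus\langle\rho_1\rangle .
\]

\begin{definition}
Let $D\ge2$ and $0<\theta\le2/3$. A {\it relay system of type} $(D,\theta)$ assigns, to each integer $z\ge0$ and each space $B'$ with $\dim B'\le3z$, a relay $\RR$ from $(K,B^+)$ to $(A,B')$. We require that $\#Y=D$, that $\dim B^+=2z+c_0$, and that
\begin{align}
\sum_yn_y&\le\theta n+c&&\text{for all words of length }n,\label{R1}\\
f_{\RR\Gamma}(x)&\ge Df_\Gamma(\theta x/D)-c(z+1)&&\text{for all }\Gamma\text{ and }x\ge0.\label{R2}
\end{align}
Here the constants $c_0$ and $c$ depend only on the system.
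\end{definition}

\subsection{The line relay.}

\begin{lemma}
There is a relay system of type $(10,2/3)$ with $c_0=7$.
\end{lemma}

\begin{proof}
Put $Y:=\{0,\dots,9\}$, and let $s_i$ be the transposition of $i-1$ and $i$. An element $k\in K$ acts by
\[
s_1^{k_0}s_3^{k_1}s_5^{k_2}s_7^{k_0}s_9^{k_1}.
\]
Put $Z:=\F^z$, and choose linear maps $p_1,p_2,p_3:Z\to B'$ whose images together span $B'$. Put $B^+:=\F^4\oplus A\oplus Z\oplus Z$ and
\[
H_1:=\{5,\dots,9\},\qquad H_2:=\{7,8,9\},\qquad H_3:=\{9\}.
\]
The letter $(\epsilon,a,x_1,x_2)\in B^+$ acts by $s_2^{\epsilon_1}s_4^{\epsilon_2}s_6^{\epsilon_3}s_8^{\epsilon_4}$. With $x_3:=x_1+x_2$, it writes
\[
a\ \text{ at }0,\qquad\sum_{j\,:\,y\in H_j}p_j(x_j)\ \text{ at }y\in H_1 .
\]
The sets $\{0\}$ and $H_j$ are $B^+$-invariant. So this is a relay with $Y'=\{0\}$ and $Y''=H_1$.

\smallskip
{\it Proof of} \eqref{R1}. Between two runs, a particle travels from $0$ to $5$, and so is moved upwards by each of $s_1,s_3,s_5$. Each of the letters $a_1,\dots,a_{n-1}$ makes at most two such moves. Hence $3\sum_y(n_y-1)\le2n$.

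\smallskip
{\it Proof of} \eqref{R2}. We proceed in two steps.

a) {\it The motion.} We define the permutations of a bi-infinite sequence $\cdots b_ta_tb_{t+1}\cdots$. For each integer $t\not\equiv0\bmod3$, we launch a {\it wave}. It puts $s_1$ into $a_t$, $s_2$ into $b_{t+1}$, $s_3$ into $a_{t+1}$, and so on up to $s_9$ in $a_{t+4}$. Then $a_t$ contains $s_{2j+1}$ if and only if $t\not\equiv j\bmod3$. So it is given by an element of $K$, and it contains exactly two of $s_5,s_7,s_9$.

If two transpositions from different waves have a point in common, then the one from the earlier wave acts first. So each particle follows the same route as if the waves were performed one after another. A wave carries the particle at $0$ to $9$, and lowers all the others by one. Thus each particle is launched from $0$ by every tenth wave. Between two of its launches, it makes exactly one stay in each $H_j$.

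b) {\it The writing.} Let $w^y$ $(y\in Y)$ be arbitrary words of length $m$ over $(A,B')$. Take the segment $b_1a_1\cdots b_na_n$ with $n=15(m+1)$. It contains $10(m+1)$ launches, and hence $m+1$ for each particle.

A particle launched by $a_t$ stands at $0$ during $b_t$. At these moments we write the successive $A$-letters of its word, and at all other moments we write zero at $0$. Express each $B'$-letter of $w^y$ as $p_1(\xi_1)+p_2(\xi_2)+p_3(\xi_3)$. We require that the sum of the values of $x_j$ over the corresponding stay of $y$ in $H_j$ be $\xi_j$. For a stay which precedes the first launch of $y$, or which follows its last launch and ends within the segment, we require the sum to be zero.

We meet these requirements by induction on $t$. A stay in $H_j$ ends at $a_t$ exactly when $a_t$ contains $s_{2j+3}$. So two stays end at $a_t$, and they belong to different indices $j$. Any two of $x_1,x_2,x_1+x_2$ can be prescribed independently. Hence $(x_1,x_2)$ in $b_t$ can be chosen so that both sums are correct.

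The section of the particle $y$ is now $w^y$, followed by an element of $B'$ which comes from its unfinished stays. Therefore
\[
f_{\RR\Gamma}(15(m+1))\ge10\,(f_\Gamma(m)-\dim B').
\]
Together with \eqref{lip} and $\dim B'\le3z$, this gives \eqref{R2}.
\end{proof}

\subsection{Relays of small rate.}

\begin{lemma}
There is a constant $C$ such that, for every $j\ge1$, there is a relay system of type $(20\cdot2^j,\theta)$ with $\theta\le C\kappa^j$.
\end{lemma}

\begin{proof}
Let $B^+$ be as in 5.2. We construct a relay $\mathcal T$ from $(K,V\oplus K\oplus B^+)$ to $(K,B^+)$ on the set $X_{j+1}$, which has $D_1:=2^{j+1}$ points. The space $K$ acts through a surjection onto $\langle\sa\rangle$. The letter $(x,k,b)$ acts by $x\in V$, writes $k$ at $1^j0$, and writes $b$ at $1^j1$. Both points are fixed by $V$. The resulting permutation group $\Pi$ is transitive, by 4.2 Assertion iii).

\smallskip
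a) {\it The rate.} Call a particle {\it ready} if it has not been written on, or was last written on at $1^j0$. Consider the finite directed graph whose vertices are the possible sets of positions of the ready particles, and whose edges are the steps $a_{t-1}b_t$. Give an edge the weight $1$ if a run begins in that step, and $0$ otherwise. This graph does not depend on $B^+$ or on the written letters.

Let $\theta_1$ be the largest mean weight of a cycle. Then $0<\theta_1\le1$, the positivity coming from the transitivity of $\Pi$. Decomposing a path into cycles, we get
\[
\sum_yn_y\le\theta_1n+O(1).
\]
Here and in b), the implied constants depend only on $j$.

b) {\it The rate is attained uniformly.} Let $u$ be a word of length $\ell$ which traces an optimal cycle. Passing to a power, we assume that its permutation is trivial. Under $u^q$, the particle $y$ has $qc_y+O(1)$ runs, where $\sum_yc_y=\theta_1\ell$. Fix a word $w_\pi$ for each $\pi\in\Pi$. The word $\prod_\pi w_\pi u^qw_\pi^{-1}$ has length $n=q\ell\,\#\Pi+O(1)$. By transitivity, it gives each particle $\theta_1n/D_1+O(1)$ runs.

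The written letters can be chosen freely, so a particle with $m+2$ runs can receive any word of length $m$. Hence, for a $(K,B^+)$-group $\Delta$, we get from \eqref{lip} that
\[
f_{\mathcal T\Delta}(x)\ge D_1f_\Delta(\theta_1x/D_1)-O(z+1).
\]

c) {\it The rate is small.} Given a word of length $n$, replace each letter of $K$ by its image in $\langle\sa\rangle$, and each $(x,k,b)$ by $x\st$. We obtain $w\in\Phi$ with $\|w\|\le n+1$. For $v\in X_j$, the section $w_v$ is a product of letters $\sa$ and letters in $V\st$. The latter occur exactly when the particles $v0$ and $v1$ are written on. The place of each writing is determined by the parity of the number of preceding letters $\sa$.

No syllable containing $\st$ cancels in the reduction of $w_v$, since all the exponents of $\st$ are positive. So each change of place uses a letter $\sa$ of the reduced word. Thus each of the two particles has at most $1+\|w_v\|/\|\sa\|$ runs. By \eqref{contr}, we get $\theta_1\le2\kappa^j/\|\sa\|$.

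\smallskip
Finally, let $\RR$ be the line relay. Then $\Gamma\mapsto\mathcal T\RR\Gamma$ is given by a relay on $X_{j+1}\times\{0,\dots,9\}$. By a), b) and 5.2, it satisfies \eqref{R1} and \eqref{R2} with $D=10D_1$ and $\theta=2\theta_1/3$.
\end{proof}

\section{Towers and the asymptotic realization}

We fix a relay system of type $(D,\theta)$ and iterate it. The lamplighter group on the $i$th floor contributes a concave function whose slopes are multiples of $\theta^i$, and these contributions add up.

\subsection{Construction of a tower.}

For each $i\ge0$, let an integer $z_i\ge0$ and a list $\mathbf m_i=(m_{i1},\dots,m_{ir_i})$ be given. Assume that
\begin{equation}\label{fit}
N_{i+1}\le3z_i,\qquad\text{where}\quad N_i:=2z_i+c_0+1+r_i .
\end{equation}
Put $B_i:=B_i^+\oplus\langle\rho_0\rangle\oplus\F^{r_i}$, where $\dim B_i^+=2z_i+c_0$. Then $\dim B_i=N_i$, and the system provides a relay $\RR_i$ from $(K,B_i^+)$ to $(A,B_{i+1})$.

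A word over $(A,B_i)$ has an image in $L(\mathbf m_i)$, a permutation of $Y$, and $D$ sections, which are words over $(A,B_{i+1})$. We identify two words if they, and all of their corresponding iterated sections, have the same lamplighter images and the same permutations. This defines $(A,B_i)$-groups $\Gamma^i$ satisfying
\begin{equation}\label{tower}
\Gamma^i=\RR_i\Gamma^{i+1}\times L(\mathbf m_i).
\end{equation}
We call this sequence a {\it tower}, and we put $f_i:=f_{\Gamma^i}$.

\subsection{The log-volume of a tower.}

Put
\[
g_i(x):=\theta^i\sum_{l=1}^{r_i}\min\bigl(x,(D/\theta)^im_{il}\bigr),\qquad
E_k(n):=\sum_{i=0}^kD^i\bigl(N_i+\log(n+2)\bigr).
\]

\begin{lemma}
There is $C$, depending only on the relay system, such that for all $n,k\ge0$,
\begin{align}
f_0(n)&\le\sum_{i<k}g_i(n)+\theta^k(N_k+3)n+CE_k(n),\label{up}\\
f_0(n)&\ge\sum_{i<k}g_i(n)+D^kf_k\bigl((\theta/D)^kn\bigr)-CE_k(n).\label{low}
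\end{align}
\end{lemma}

\begin{proof}
Put $h_i(x):=\sum_l\min(x,m_{il})$, so that $g_i(x)=D^ih_i((\theta/D)^ix)$. By \eqref{tower}, \eqref{prod}, \eqref{lamp} and \eqref{R2}, we have
\begin{equation}\label{step}
f_i(x)\ge h_i(x)+Df_{i+1}(\theta x/D)-CN_i .
\end{equation}
Iteration gives \eqref{low}.

Suppose that $f_{i+1}\le\varphi$ with $\varphi$ concave. For a word of length $n$, there are at most $D!\,(n+1)^D$ possibilities for the permutation and the numbers $n_y$. So \eqref{R1} and Jensen's inequality give
\[
f_i(x)\le h_i(x)+D\,\varphi\bigl((\theta x+c)/D\bigr)+C\log(x+2).
\]
The right hand side is again concave. We start from the bound $f_k(x)\le(N_k+3)(x+1)$, and descend to $i=0$. The argument which occurs on the $i$th floor is at most $(\theta/D)^in+c$, and the slopes of $h_i$ are at most $N_i$. This gives \eqref{up}.
\end{proof}

\subsection{Realization of a concave function.}

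\begin{thm}
Let $g$ be a concave function.

{\bf 1.} There is a group $\Gamma$ with a finite symmetric generating system $G$ such that
\[
\log\#\Gamma_n=g(n)+O(n^{\alpha_1}).
\]

{\bf 2.} Suppose that $g(x)\ge x^\beta$ for some $\beta>\alpha_0$ and all large $x$. Then there is such a pair $(\Gamma,G)$ with
\[
\lim_{n\to\infty}\frac{\log\#\Gamma_n}{g(n)}=1 .
\]
\end{thm}

\begin{proof}
Let $g'$ be the right derivative, and put $\sigma:=\lim_{x\to\infty}g'(x)$. For $s>0$, let $T(s)<\infty$ be the length of the interval $\{x>0\mid g'(x)>\sigma+s\}$. Then $T$ is non-increasing, and
\begin{equation}\label{layer}
g(n)=g(0+)+\sigma n+\int_0^\infty\min(n,T(s))\,ds .
\end{equation}
For a fixed $s_0>0$, the integral over $s\ge s_0$ is bounded in $n$. We shall make $\sum_ig_i$ a Riemann sum for the remaining part.

\smallskip
{\bf 1.} We use the line relay, so that $D=10$, $\theta=2/3$ and $D/\theta=15$. Put $\nu_i:=(45/2)^i$. For $n\ge1$, let $k$ be the least integer with $\nu_k\ge3n$. Then
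\begin{equation}\label{scale}
\theta^kn\le15^k=\nu_k^{\alpha_1}=O(n^{\alpha_1}).
\end{equation}

a) {\it Choice of the lists.} Put $\sigma_i:=g'(\nu_i)-\sigma$. For $\sigma_{i+1}<s<\sigma_i$, we have $\nu_i\le T(s)\le\nu_{i+1}$. Cut the interval $(\sigma_{i+1},\sigma_i)$ into pieces of length $\theta^i$ and one shorter remainder. For the midpoint $s$ of each full piece, put the entry $\lceil15^{-i}T(s)\rceil$ into $\mathbf m_i$. Further, write $\sigma=\sum_ie_i\theta^i$ with integers $e_i\ge0$, and put $e_i$ entries $\infty$ into $\mathbf m_i$. Then
\begin{equation}\label{long}
m_{il}\ge(3/2)^i,\qquad\sum_ir_i\theta^i\le\sigma_0+\sigma .
\end{equation}

We compare $g_i(n)-e_i\theta^in$ with the integral in \eqref{layer} over $(\sigma_{i+1},\sigma_i)$. The integrand is monotone, so the error of the Riemann sum is at most $2\theta^i\min(n,\nu_{i+1})$. The rounding of the entries causes an error of at most $\sigma_015^i$ if $i<k$, and no error if $i\ge k$. Summing over $i$ and using \eqref{scale}, we obtain
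\begin{equation}\label{approx}
\sum_{i\ge0}g_i(n)=g(n)+O(15^k).
\end{equation}

b) {\it Choice of the alphabets.} Put $R_i:=\sum_{j\ge i}r_j\theta^{j-i}$, so that $R_i=r_i+\frac23R_{i+1}$ and $R_i=O((3/2)^i)$. Put $z_i:=\lceil R_{i+1}/3\rceil+10$. Then
\[
N_i=2z_i+8+r_i\le R_i+30,\qquad3z_i\ge R_{i+1}+30 .
\]
So \eqref{fit} holds, and $E_k(n)=O(15^k)$. By \eqref{long}, we have $\sum_{i\ge k}g_i(n)=\theta^kR_kn$. Hence \eqref{up} gives
\[
f_0(n)\le\sum_{i\ge0}g_i(n)+33\,\theta^kn+O(15^k).
\]

c) {\it The floors above $k$.} Put $m:=\lfloor15^{-k}n\rfloor$. We claim that $f_k(m)\ge R_km$. We may assume that $m\ge1$, and then $2m+1\le3m\le(3/2)^k$.

Let $\tilde\Gamma^i$ be the tower with the same relays, in which all the entries of the lists are replaced by $\infty$. The iterated sections of a word of length $m$ have length at most $m$. By \eqref{long} and 3.3 Assertion, two such words agree in $\Gamma^k$ if and only if they agree in $\tilde\Gamma^k$. So $f_k(m)=f_{\tilde\Gamma^k}(m)$.

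Put $\lambda_i:=\lim_{x\to\infty}f_{\tilde\Gamma^i}(x)/x$. By \eqref{step}, we have $\lambda_i\ge r_i+\theta\lambda_{i+1}$ for all $i$, and hence $\lambda_k\ge R_k$. Subadditivity gives $f_{\tilde\Gamma^k}(m)\ge\lambda_km$, which proves the claim.

Now \eqref{low} gives $f_0(n)\ge\sum_{i\ge0}g_i(n)-O(15^k)$. With b), \eqref{approx} and \eqref{scale}, this proves 1.\ for $\Gamma:=\Gamma^0$.

\smallskip
{\bf 2.} If $\sigma>0$, this follows from 1. So let $\sigma=0$. By 5.3 Lemma with $j$ large, there is a relay system with
\[
\alpha:=\frac{\log(5D/4)}{\log(D/\theta)}<\beta .
\]
Put $r_i:=\lceil(5/4)^i\rceil$ and $z_i:=\lceil M(5/4)^i\rceil$. Since $2\cdot\frac54<3$, the condition \eqref{fit} holds for a large constant $M$.

This time, put $\sigma_i:=\sum_{j\ge i}r_j\theta^j$, which lies between two positive multiples of $(5\theta/4)^i$. Cut $(\sigma_{i+1},\sigma_i)$ into $r_i$ pieces of length $\theta^i$. For the midpoint $s$ of each piece, put the entry $\lfloor(\theta/D)^iT(s)\rfloor+1$ into $\mathbf m_i$. Then $g_i(n)$ differs from the integral over $(\sigma_{i+1},\sigma_i)$ by at most $r_iD^i+\delta_i(n)$, where
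\[
\delta_i(n):=\theta^i\min(n,T(\sigma_{i+1})).
\]

Let $k$ be the least integer with $(D/\theta)^k\ge n$. Each of $E_k(n)$, $\theta^k(N_k+3)n$, $\sigma_kn$ and $\sum_{i<k}r_iD^i$ is $O((5D/4)^k)=O(n^\alpha)$. So 6.2 Lemma and \eqref{layer} give
\[
|f_0(n)-g(n)|\le O(n^\alpha)+\sum_{i\ge0}\delta_i(n).
\]
For each $i$, the function $\delta_i$ is bounded, so $\delta_i(n)/g(n)\to0$. By \eqref{layer}, we have $g(n)\ge\sigma_{i+1}\min(n,T(\sigma_{i+1}))$, so $\delta_i(n)/g(n)=O((4/5)^i)$ uniformly in $n$. By dominated convergence, $\sum_i\delta_i(n)=o(g(n))$.
\end{proof}

\section{Classification up to equivalence}

Theorem 2 does not decide the equivalence class when the increments of $g$ are small compared with the error term. We now give up the exact scale of $n$, and reduce the additive error to $O(n^{\alpha_0})$. In 7.1 and in the estimates of 7.2, the letters $c$ and $C$ denote absolute positive constants.

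\subsection{A diagonal product of finite groups.}

For an odd integer $m$, let $\bar L(m)$ be the quotient of $L(m)$ in which $D_\infty$ is replaced by its image acting on $\Z/m$. Map $\Phi$ to $\bar L(m)$ by
\[
\sa\mapsto\rho_1,\qquad\sfb,\sfc\mapsto\rho_0,\qquad\sd\mapsto e,\qquad\st\mapsto\text{the lamp at }0 .
\]
Let odd integers $m_0,m_1,\dots\ge1$ be given. Let $F_j$ be the image of $\Phi$ in $\bar L(m_j)\wr\mathfrak S_{X_{3j}}$, and let $\Gamma$ be the image of $\Phi$ in $\prod_jF_j$. We denote by $f$ its log-volume for the generators $\sa,\sfb,\sfc,\sd,\st$.

\begin{lemma}
For all $n,k\ge0$ and all integers $0\le q_j<m_j$, one has
\begin{gather}
f(n)\le\sum_{j<k}8^j(m_j+\log m_j)+C(\kappa^{3k}n+8^k),\label{dup}\\
f\Bigl(C\sum_{j\le k}\eta^{3j}(q_j+1)\Bigr)\ge\sum_{j\le k}8^jq_j .\label{dlow}
\end{gather}
\end{lemma}

\begin{proof}
The binary tree of depth $3j$ has fewer than $2^{8^j}$ automorphisms. So $\log\#F_j\le8^j(m_j+\log m_j+2)$. The image of $w\in\Phi$ in $\prod_{j\ge k}F_j$ is determined by its permutation of $X_{3k}$ and by its sections there, with the exponents of $\st$ read modulo $2$. If $w$ has $n$ letters, then by \eqref{contr} these $8^k$ sections have at most $C(\kappa^{3k}n+8^k)$ syllables in all. This proves \eqref{dup}.

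For \eqref{dlow}, consider the word $W:=\prod_{j\le k}u_{3j}^{\,q_j+1}$. By 4.2 Assertion i), its length $|W|$ is at most $C\sum_{j\le k}\eta^{3j}(q_j+1)$. In each $F_j$, a conjugate of $\st$ is a single lamp on a single particle. So the elements $p\st p^{-1}$, for the prefixes $p$ of $W$, span an $\F$-vector space $U\subset\Gamma$. Inserting letters $\st$ into $W$, we see that $UW\subset\Gamma_{2|W|+1}$. It remains to bound $\dim U$ from below.

For $v\in X_{3j}$ and $0\le q\le q_j$, let $\lambda(v,q)$ be the conjugate $p\st p^{-1}$ with $p=u_{3j}^{\,q}\,p(v)$. We use 4.2 Assertion ii) and iii). In $F_j$, this element is a lamp on the particle $v$, shifted by $\pm16q$ from $\lambda(v,0)$. Since $m_j$ is odd, all these lamps are distinct. In $F_{j'}$ with $j'>j$, the element $u_{3j}$ is trivial, so $\lambda(v,q)=\lambda(v,0)$.

Thus the $8^jq_j$ differences $\lambda(v,q)-\lambda(v,0)$ with $q\ge1$ are linearly independent in $F_j$, and vanish in all later factors. Conjugation by the prefix $\prod_{i<j}u_{3i}^{\,q_i+1}$ preserves both properties, and moves them into $U$. By triangularity, $\dim U\ge\sum_{j\le k}8^jq_j$.
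\end{proof}

\subsection{The characterization of growth types.}

\begin{thm}
Let $u$ be a non-decreasing function such that, for some $L>1$,
\begin{equation}\label{incr}
u(Lx)\ge u(x)+x^{\alpha_0}\qquad\text{for all large }x .
\end{equation}
Then the following conditions are equivalent.

{\rm i)} $u$ is equivalent to the log-volume of a finitely generated group.

{\rm ii)} $u$ is equivalent to the log-volume of a finitely generated cancellative monoid.

{\rm iii)} $u$ is equivalent to a concave function.
\end{thm}

\begin{proof}
In view of Theorem 1, we need only deduce i) from iii). Let $u\simeq g$ with $g$ concave. If $g(x)/x$ does not tend to $0$, a free group of rank two will do. So we assume that it tends to $0$.

\smallskip
a) {\it Normalization.} The property \eqref{incr} passes to $g$, with another $L$. By concavity, $g(2x)-g(x)$ is then bounded below by a positive multiple of $x^{\alpha_0}$. We may replace $g(x)$ by $g(L'x)$ for a large $L'$. So we assume that
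\begin{equation}\label{big}
g(2x)-g(x)\ge\Lambda x^{\alpha_0}\qquad\text{for all large }x,
\end{equation}
where $\Lambda\ge1$ is an absolute constant, to be fixed at the end.

b) {\it Choice of the $m_j$.} The slopes $\epsilon_i:=2^{-i}(g(2^{i+1})-g(2^i))$ are non-increasing and tend to $0$. Choose $i_0$ such that $2^{i(\alpha_0-1)}\le\epsilon_i\le1$ for $i\ge i_0$, and put $g_*:=g(2^{i_0})$. For $i\ge i_0$, define the integer $j(i)$ by
\[
\kappa^{3j(i)+3}<\epsilon_i\le\kappa^{3j(i)} .
\]
It is non-decreasing in $i$ and tends to infinity. Put $S_j:=\sum_{j(i)=j}2^i\epsilon_i$, and let $m_j$ be the least odd integer greater than $S_j/8^j$. Let $f$ be as in 7.1.

Fix $i\ge i_0$, and put $N:=2^i$ and $k:=j(i)$. From $\kappa^{3k}\ge N^{\alpha_0-1}$, we get
\begin{equation}\label{depth}
\eta^{3k}\le N,\qquad8^k\le N^{\alpha_0}.
\end{equation}

c) {\it Upper bound.} For $j<k$, only indices smaller than $i$ contribute to $S_j$. Hence $\sum_{j<k}S_j\le g(N)-g_*$ and $S_j\le\kappa^{3j}N$. The latter gives $m_j\le3y_j$, where $y_j:=N\eta^{-3j}\ge1$. Since the $y_j$ form a geometric progression,
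\[
\sum_{j<k}8^j\log m_j\le N^{\alpha_0}\sum_{j<k}y_j^{-\alpha_0}\log(3y_j)\le CN^{\alpha_0}.
\]
Also $8^jm_j\le S_j+2\cdot8^j$. If $n\le cN$ with $c$ small, the term $C\kappa^{3k}n$ in \eqref{dup} is at most $\epsilon_iN=g(2N)-g(N)$. Therefore
\begin{equation}\label{fin1}
f(cN)\le g(2N)+CN^{\alpha_0}.
\end{equation}

d) {\it Lower bound.} For $j\le k$, let $S'_j$ be the part of $S_j$ which comes from the indices smaller than $i$. Put $q_j:=\lfloor S'_j/8^j\rfloor<m_j$. Then $\sum_jS'_j=g(N)-g_*$, and
\[
\sum_{j\le k}\eta^{3j}q_j\le\sum_{j\le k}\kappa^{-3j}S'_j\le\sum_{i'<i}2^{i'}\le N .
\]
So \eqref{dlow} and \eqref{depth} give
\begin{equation}\label{fin2}
f(CN)\ge g(N)-g_*-2N^{\alpha_0}.
\end{equation}

Now take $\Lambda$ large. By \eqref{big}, the bounds \eqref{fin1} and \eqref{fin2} give $f(cN)\le g(4N)$ and $f(CN)\ge g(N/2)$ for all large powers $N$ of $2$. Hence $f\simeq g$.
\end{proof}

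\begin{cor}
{\bf 1.} The functions $f_{\Gamma,G}(x)+x^{\alpha_0}$, where $\Gamma$ runs over the finitely generated groups, represent the same equivalence classes as the functions $g(x)+x^{\alpha_0}$, where $g$ runs over the concave functions. Each of these classes contains the log-volume of a group.

{\bf 2.} Let $u\ge0$ be non-decreasing and subadditive, with $u(x)\ge x^{\alpha_0}$ for large $x$. Then there is a group whose log-volume lies, for large $x$, between two positive multiples of $u$.
\end{cor}

\begin{proof}
1. One inclusion is Theorem 1. Conversely, Theorem 3 gives a group with $f\simeq g+x^{\alpha_0}$, and then $f+x^{\alpha_0}\simeq g+2x^{\alpha_0}\simeq g+x^{\alpha_0}$.

2. The function $g(x):=\inf_{y>0}u(y)(1+x/y)$ is concave, and $u\le g\le2u$ for $x>0$. Apply Theorem 3 to $g+x^{\alpha_0}$. A linear rescaling of $x$ changes a concave function by at most a bounded factor.
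\end{proof}

\section{Concluding Remarks and Problems}

We close with the questions which our methods leave open.

\medskip\noindent
{\bf 1.} Some hypothesis on the increments is needed in Theorem 3. By \cite{BGT}, a group for which $f(2n)-f(n)$ is bounded along a sequence of radii is virtually nilpotent. Our proof does not show that $\alpha_0$ is the right exponent.

\smallskip
{\bf Problem 1.} Find the infimum of the exponents which can replace $\alpha_0$ in \eqref{incr}.

\medskip\noindent
{\bf 2.} The exponent $\alpha_1$ comes from the size of the line relay, and we have no reason to think it optimal. The relays of 5.3 are more economical, but they enlarge the alphabet only by the factor $3/2$, and not by $1/\theta$.

\smallskip
{\bf Problem 2.} Does the first statement of Theorem 2 hold with the error $O(n^{\alpha_0})$?

\medskip\noindent
{\bf 3.} Theorem 1 determines $f$ only up to the rescaling by $6$. A positive answer to the next question would turn the second statement of Theorem 2 into a characterization.

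\smallskip
{\bf Problem 3.} Given a Cayley graph of an infinite group, is there always a concave function $g$ with $f(n)/g(n)\to1$?

\medskip\noindent
{\bf 4.} Take $g(x)=x+x^{\beta}$ in Theorem 2, with $\alpha_1<\beta<1$. The growth series has radius of convergence $1/2$, and $2^{-n}\#\Gamma_n=2^{(1+o(1))n^\beta}$. So the series does not extend meromorphically to a larger disc, and the residue formula \cite[11.5 Theorem 6]{Sa} does not apply. These groups are test cases for the integral formula proposed in \cite[\S12, Problem 1]{Sa}.

\smallskip
{\bf Problem 4.} Determine the limit space $\Omega(\Gamma,G)$ of \cite{Sa} for the towers of \S6.

\end{document}
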